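\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Band gaps at weak contrast]{Band gaps at weak contrast:\\ the quadratic law in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

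\begin{abstract}
The widest spectral gap which a periodic medium of small contrast $\delta$ can open at a given frequency is studied, the period being unrestricted. Complete gaps of width $\delta^2$, up to a logarithmic factor, are constructed for scalar waves in every dimension $d\ge3$, and for the three-dimensional Maxwell system with anisotropic permittivity and constant permeability. A matching upper bound is proved for all media without strong long-wave fluctuations, a class which contains the constructed ones. The main tool is a concentration inequality on the isospectral torus of a finite-gap Hill operator.
\end{abstract}

\maketitle

{\scriptsize
\emph{2020 Mathematics Subject Classification.} Primary: 35P15; Secondary: 35Q61, 34L40, 35B27

\emph{Key words.} Periodic media, photonic band gaps, weak contrast, finite-gap potentials
}

\section{Introduction}
Spectral gaps of multidimensional periodic media are usually produced by a large contrast. This is the mechanism in the works of A.~Figotin and P.~Kuchment \cite{FK}, R.~Hempel and K.~Lienau \cite{HL} and V.V.~Zhikov \cite{Zh}; see \cite{Ku} for a survey. N.~Filonov \cite{Fil} obtained gaps for the three-dimensional Maxwell operator with piecewise constant coefficients, and \cite{AGQ} treats high-frequency gaps for planar TE modes within a fixed ellipticity class. In computations, three-dimensional dielectric crystals lose their complete gap when the ratio of the refractive indices falls below about two \cite{HCS,Men}.

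The situation changes if the period may be much longer than the wavelength. D.~Damanik, J.~Fillman and A.~Gorodetski \cite{DFG} opened gaps for multidimensional Schr\"odinger operators by adding one-dimensional potentials with very thin spectra. In optics, L.~Maiwald et al.\ \cite{Mai} proposed to superpose many weak gratings. A heuristic count shows what to expect from such a superposition. A grating of amplitude $g$ opens a gap of width $g$ for the directions in a cap of radius $g^{1/2}$. In three dimensions $g^{-1}$ caps cover the sphere, and $g^{-1}$ gratings with unrelated phases have total amplitude $\delta\sim g^{1/2}$. This suggests the quadratic law $g\sim\delta^2$. The count proves neither inequality, since neighbouring gratings interact at the order of the gap itself. For $d=4$ it suggests only $\delta^4$, and for $d\ge5$ no gap at all.

Here we prove the quadratic law. Let $\Gamma_d(\delta)$ and $\Gamma_M(\delta)$ be the largest half-widths of a gap centred at the unit frequency, for scalar waves in $\R^d$ and for non-magnetic anisotropic dielectrics in $\R^3$ respectively. The competing media have contrast at most $\delta$ and obey a mild bound on their long-wave fluctuations, see \eqref{ir}. Then, for every $d\ge3$,
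\begin{equation}\label{main}
\frac{c\,\delta^2}{|\log\delta|^{3}}\le\Gamma_d(\delta)\le C\delta^2|\log\delta|^3,\qquad
\frac{c\,\delta^2}{|\log\delta|^{10}}\le\Gamma_M(\delta)\le C\delta^2|\log\delta|^3,
\end{equation}
see Theorems \ref{ta}, \ref{tb} and \ref{upper}. For scalar waves two phases suffice. For a mixture of two \emph{isotropic} dielectrics we obtain the exponent $4$, see Theorem \ref{twophase}, and we do not claim that this one is optimal.

As in \cite{DFG}, we add one-dimensional potentials. Thinness of their bands does not by itself give \eqref{main}. We place all the bands on an arithmetic progression of step $g$, a property which survives addition. Inverse spectral theory provides a torus of potentials with such a spectrum. Some of them have size one, but we show that most have size $g^{1/2}$, up to a logarithm. This is a nonlinear counterpart of the Salem--Zygmund bound \cite{SZ}. The Maxwell system does not separate. We compare it with Witten's Laplacian on vector fields \cite{Wit}, which does, and cancel the second-order discrepancy by three rapidly oscillating laminates.

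Section 2 fixes the setting. The media are constructed in Section 3 and their gaps are established in Section 4. Section 5 contains the upper bound and the passage to two phases. Two computations are placed in the appendices.

\section{Formulation of the problem and notation}
We treat two self-adjoint operators with bounded measurable real periodic coefficients. The lattice of periods is arbitrary.
\begin{itemize}
\item[(a)] The operator $H_V=-\Delta+V$ in $L^2(\R^d)$, $d\ge3$.
\item[(b)] The Maxwell operator $\cM_\e=\curl\e^{-1}\curl$ on the divergence-free fields in $L^2(\R^3;\mathbb C^3)$, where $\e(x)$ is a symmetric matrix close to $I$.
\end{itemize}
By scaling, it is enough to look for gaps around the point $1$. Case (a) also covers the acoustic problem $-\Delta u=\lambda\rho u$ with $\rho=1-V$. Indeed, $\rho^{-1/2}(-\Delta)\rho^{-1/2}-1=\rho^{-1/2}(H_V-1)\rho^{-1/2}$, so the distances from $1$ to the two spectra agree within a factor $1+O(\|V\|_\infty)$.

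Write a scalar or matrix periodic function as $W=\sum_k\widehat W(k)e^{ik\cdot x}$, and let $|\cdot|$ be the Euclidean norm. We say that $W\in\cW_\delta$ if $|W|\le\delta$ and
\begin{equation}\label{ir}
\sum_{|k|\le r}|\widehat W(k)|^2\le\delta^2r+\delta^4,\qquad 0<r\le1 .
\end{equation}
The superpositions of gratings described above satisfy \eqref{ir} trivially, since all their wave vectors have length $2$. The power $r$ is that of a laminate with short-range disorder; short-range disorder in $\R^d$ would give $r^d$. We set
\[
\Gamma_d(\delta)=\sup_{V\in\cW_\delta}\dist(1,\sigma(H_V)),\qquad
\Gamma_M(\delta)=\sup_{\e-I\in\cW_\delta}\dist(1,\sigma(\cM_\e)).
\]

By Floquet theory each spectrum is the union, over the quasimomenta $\theta$, of the discrete spectra of the $\theta$-quasiperiodic problems on a cell. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and norm in $L^2$ of the cell. A quasiperiodic function is a sum of exponentials $e^{ip\cdot x}$, and $p$ is called the wave vector. The mean of a periodic function $f$ is $\langle f\rangle$, and $\osc f=\max f-\min f$. Positive constants $c,C$ depend only on $d$, unless stated otherwise.

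The constructions use a small parameter $g$, and
\begin{equation}\label{par}
\begin{gathered}
g=\frac1{n+3/4}\ \ (n\in\mathbb N),\qquad N=\lceil2/g\rceil,\qquad L=g^{-4},\qquad \vartheta=\frac1{2d},\\
\ell=\log(1/g),\qquad \eta_0=(g\ell)^{1/2},\qquad \eta=\eta_0\ell .
\end{gathered}
\end{equation}

\section{Construction of the media}

\subsection{A one-dimensional problem}
Let $\beta_j=jg$ and $(j-1)g<\alpha_j<\beta_j$ for $1\le j\le N$. We introduce the bands $I_j=[(j-1)g,\alpha_j]$, the closed gaps $J_j=[\alpha_j,\beta_j]$, and
\[
\Sigma=I_1\cup\dots\cup I_N\cup[\beta_N,\infty),\qquad R(z)=z\prod_{j=1}^N(z-\alpha_j)(z-\beta_j).
\]
Let $\omega_j(z)$ be the harmonic measure of $\Sigma\cap[\beta_j,\infty)$ in $\mathbb C\setminus\Sigma$, seen from $z$. Thus
\begin{equation}\label{norm}
0\le\omega_j\le1,\qquad \int_{J_i}d\omega_j=\delta_{ij}.
\end{equation}
On the gaps, $\omega_j'$ is a polynomial of degree less than $N$ divided by $\sqrt{-R}$. We use the following classical facts of finite-gap theory, see \cite[Chapter 1]{GH}, \cite{SY} and \cite{JM}.

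\smallskip
(F1) There is a translation invariant family $\cT$, the isospectral torus, of smooth real potentials $v$ such that $-d^2/dx^2+v$ has spectrum $\Sigma$. It is parametrized by the Dirichlet data $(\mu_i,\sigma_i)\in J_i\times\{\pm1\}$, the signs being identified at the ends of $J_i$. The Abel map
\[
v\mapsto\Big(\tfrac12\sum_i\sigma_i\big(\omega_j(\mu_i)-\omega_j(\alpha_i)\big)\Big)_{j=1}^N
\]
is a bijection onto $\R^N/\mathbb Z^N$. It turns translation into a linear flow whose frequencies are, up to sign, the numbers $\nu([0,\alpha_j])$. Here $\nu$ is the density of states measure.

(F2) Let $\mu_j(x)$ be the Dirichlet data of $v(x+\cdot)$, and let $G_\kappa(x)$ be the diagonal Green function at the energy $-\kappa^2<0$. Then
\begin{gather}
v=\sum_j(\alpha_j+\beta_j-2\mu_j),\qquad v^2-\tfrac12v''=\sum_j(\alpha_j^2+\beta_j^2-2\mu_j^2),\label{trace}\\
G_\kappa=\frac{\prod_j(\mu_j+\kappa^2)}{2|R(-\kappa^2)|^{1/2}},\qquad
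|\mu_j'|=\frac{2|R(\mu_j)|^{1/2}}{\prod_{i\ne j}|\mu_j-\mu_i|}.\label{green}
\end{gather}

(F3) The measure $\nu$ and the Lyapunov exponent $\gamma(\kappa)$ at the energy $-\kappa^2$ depend only on $\Sigma$. One has
\begin{equation}\label{lyap}
\gamma(0)=0,\qquad\langle G_\kappa^{-1}\rangle=2\gamma,\qquad\langle G_\kappa\rangle=\frac{d\gamma}{d(\kappa^2)}.
\end{equation}
The Lyapunov exponent vanishes on $\Sigma$. Equivalently, by the Thouless formula, $\nu$ is the balayage onto $\Sigma$ of the free measure $d\nu_0=dt/(2\pi\sqrt t)$, $t>0$.

\begin{lemma}\label{set}
For small $g$ the $\alpha_j$ can be chosen so that $\vartheta g/2\le|I_j|\le\vartheta g$, all $v\in\cT$ have period $L$, and
\begin{equation}\label{hm}
\max_{J_i}|\omega_j-\omega_j(\alpha_i)|\le C\Big(\frac1i+\frac1{|i-j|}\Big),\qquad i\ne j .
\end{equation}
\end{lemma}
\begin{proof} This is proved in Appendix A. \end{proof}

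We fix this $\Sigma$ and equip $\cT$ with the Haar probability measure, which is translation invariant by (F1). The determinant $\det(\omega_j'(\mu_i))$ is a constant multiple of a Vandermonde determinant divided by $\prod_i\sqrt{-R(\mu_i)}$, so it has constant sign on $J_1\times\dots\times J_N$. Its integral equals $1$ by \eqref{norm}. The formula for the Abel map therefore shows that this determinant is the probability density of $(\mu_1(x),\dots,\mu_N(x))$, for every $x$.

The $\mu_j$ are not independent. Nevertheless their linear statistics concentrate as if they were. Determinants were used for a similar purpose, for orthogonal polynomial ensembles, in \cite{BD}.

\begin{lemma}\label{conc}
Let $f$ be a real $C^1$ function on the gaps whose total variation on $J_j$ is at most $a_j$, where $0<a_j\le A$. Put $f_j=\int_{J_j}f\,d\omega_j$. Then
\[
\Ex\exp\sum_j\big(f(\mu_j)-f_j\big)\le\exp\Big(C\sum_ja_j^2\Big),\qquad C=C(d,A).
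\]
\end{lemma}

\begin{proof}
Integrating the density row by row and using \eqref{norm}, we find that the expectation equals $\det(I+B)$, where
\[
B_{ij}=\int_{J_i}\big(e^{f-f_i}-1\big)\,d\omega_j .
\]
For $t\in J_i$ integration by parts gives $f(t)-f_i=\int_{J_i}(\omega_i-1_{(t,\beta_i]})\,df$, so $|f-f_i|\le a_i$ on $J_i$. Hence $\phi=e^{f-f_i}-1-(f-f_i)$ has supremum and total variation at most $Ca_i^2$ there. By the choice of $f_i$ we have $B_{ii}=\int_{J_i}\phi\,d\omega_i$, and integrating by parts we get $|B_{ii}|\le Ca_i^2$. For $j\ne i$ the function $\omega_j-\omega_j(\alpha_i)$ vanishes at both ends of $J_i$. One more integration by parts and \eqref{hm} give
\[
|B_{ij}|\le Ca_i\Big(\frac1i+\frac1{|i-j|}\Big).
\]
Replace $B_{ij}$ by $a_i^{-1}B_{ij}a_j$, which does not change $\det(I+B)$. The $j$-th column of the new matrix $I+B$ has squared length at most
\[
(1+Ca_j^2)^2+Ca_j^2\sum_{i\ne j}\Big(\frac1i+\frac1{|i-j|}\Big)^2\le1+C'a_j^2 .
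\]
Hadamard's inequality completes the proof.
\end{proof}

\begin{lemma}\label{good}
For small $g$ there is $v\in\cT$ such that $\|v\|_{C^2}\le C\eta_0$ and
\begin{equation}\label{osch}
\osc\log G_\kappa\le C\eta_0/\kappa\qquad\text{for all }\kappa=2^{-m}\in[\eta_0,1].
\end{equation}
Moreover $\gamma(\kappa)\le C\kappa$ for all $\kappa>0$.
\end{lemma}

\begin{proof}
Consider the functions
\[
f(t)=\pm\frac{\ell}{\eta_0}\,t,\qquad \pm\frac{\ell}{\eta_0}\,t^2,\qquad \pm\frac{\ell\kappa}{\eta_0}\log(t+\kappa^2),
\]
with $\kappa$ as in \eqref{osch}. The variations on $J_j$ of $t$ and $t^2$ are at most $Cg$. That of $\log(t+\kappa^2)$ is at most $Cg/(jg+\kappa^2)$, because $\alpha_j\ge cjg$. In each case Lemma \ref{conc} therefore applies with $a_j\le C$ and $\sum a_j^2\le C\ell$. By Markov's inequality, for fixed $x$ and $f$,
\[
\mathbb P\Big\{\sum_j\big(f(\mu_j(x))-f_j\big)>C_1\ell\Big\}\le g^{C_1-C}.
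\]

Since $|\mu_i-\mu_j|\ge cg|i-j|$, formula \eqref{green} gives
\[
|\mu_j'|\le C\prod_{i\ne j}\big(1+C/|i-j|\big)\le g^{-C}.
\]
So all these sums are Lipschitz in $x$ with constant $g^{-C}$. They have period $g^{-4}$, and there are $O(\ell)$ of them. For large $C_1$, a union bound over a grid of $g^{-C}$ points yields $v\in\cT$ for which each sum is at most $C_1\ell+1$ for all $x$.

By \eqref{trace} and \eqref{green}, this $v$ satisfies \eqref{osch}, and both $v$ and $v^2-\frac12v''$ have oscillation at most $C\eta_0$. The bottom of the spectrum is $0$, so $\min v\le0\le\max v$ and $|v|\le C\eta_0$. Next, $v''$ has mean zero, so $|v''|\le C\eta_0$. The bound on $v'$ follows from Landau's inequality
\begin{equation}\label{landau}
\|f'\|_\infty^2\le(\osc f)\,\|f''\|_\infty .
\end{equation}

Finally, let $\kappa>0$ be arbitrary and apply Lemma \ref{conc} to $\pm\log(t+\kappa^2)$ with $a_j=C/j$. This gives $\Ex G_\kappa(0)\,\Ex G_\kappa(0)^{-1}\le C$. By translation invariance and \eqref{lyap} the left-hand side is $d(\gamma^2)/d(\kappa^2)$. Hence $\gamma\le C\kappa$.
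\end{proof}

We also need $v$ to be small at long wavelengths. This is expressed by a bound on the logarithmic derivative of its ground state.

\begin{theorem}\label{ladder}
For small $g$ there is a smooth real $L$-periodic function $b$ with $\|b\|_{C^2}\le C\eta$ such that the spectra of both operators $-d^2/dx^2+b^2\mp b'$ lie in
\begin{equation}\label{comb}
\bigcup_{j\ge0}\,[jg,(j+\vartheta)g]\ \cup\ [2,\infty).
\end{equation}
\end{theorem}

\begin{proof}
Take $v$ from Lemma \ref{good}. Let $\psi$ be the positive periodic solution of $\psi''=v\psi$, and put $b=-\psi'/\psi$. Then $\langle b\rangle=0$ and $v=b^2-b'$. The two operators are $P^*P$ and $PP^*$ with $P=d/dx+b$. Their spectra coincide away from $0$, which gives \eqref{comb}. Since $b'=b^2-v$, it remains to show that $|b|\le C\eta$.

Let $q_\pm$ be the logarithmic derivatives of the positive Floquet solutions at the energy $-\kappa^2$, and let $h=\log G_\kappa$. The functions $q_\pm$ are periodic, and
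\[
q_\pm'+q_\pm^2=v+\kappa^2,\qquad\langle q_\pm\rangle=\pm\gamma,\qquad q_+-q_-=G_\kappa^{-1},\qquad q_++q_-=h'.
\]
Adding the two Riccati equations, we get
\begin{equation}\label{ode}
h''+\tfrac12h'^2+\tfrac12G_\kappa^{-2}=2v+2\kappa^2 .
\end{equation}
Also $(q_\pm+b)'=\kappa^2-(q_\pm-b)(q_\pm+b)$ is positive at every zero of $q_\pm+b$. A periodic function with this property has no zeros, so $q_-+b<0<q_++b$. Consequently
\begin{equation}\label{bh}
|2b+h'|\le G_\kappa^{-1}.
\end{equation}

Let $\kappa_m=2^{-m}$, $0\le m\le M$, where $M$ is the largest integer with $\kappa_M\ge C_*\eta_0$. The large constant $C_*$ is fixed below, and the other constants do not depend on it until then. Write $h_m=\log G_{\kappa_m}$. By \eqref{osch}, $\osc h_m\le C\eta_0/\kappa_m\le1$. Since $\langle G_\kappa^{-1}\rangle=2\gamma\le C\kappa$, this implies
\begin{equation}\label{G2}
G_{\kappa_m}^{-1}\le C\kappa_m,\qquad\osc G_{\kappa_m}^{-2}\le C\kappa_m\eta_0 .
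\end{equation}

Put $X=\max_m\|h_m'\|_\infty$, $y_0=h_0$ and $y_m=h_m-h_{m-1}$. For $m\ge1$ we subtract two consecutive equations \eqref{ode}, and $v$ cancels. For $m=0$ we use $\osc v\le C\eta_0$. In both cases, as $y_m''$ has mean zero,
\[
\|y_m''\|_\infty\le\osc y_m''\le2X\|y_m'\|_\infty+C\kappa_m\eta_0 .
\]
Since $\osc y_m\le C\eta_0/\kappa_m$, inequality \eqref{landau} yields
\[
\|y_m'\|_\infty\le CX\eta_0/\kappa_m+C\eta_0 .
\]
Summation over $m$ gives $X\le CX/C_*+C\eta_0\ell$. Fixing $C_*\ge2C$, we get $X\le C\eta$. Now \eqref{bh} and \eqref{G2} with $m=M$ give $|b|\le C\eta$.
\end{proof}

\subsection{Case (a): the potential}
With $b$ from Theorem \ref{ladder}, let $b_j=b(x_j)$ and
\begin{equation}\label{V}
\bb=(b_1,\dots,b_d),\qquad V=|\bb|^2-\dv\bb=\sum_jv(x_j).
\end{equation}
By Parseval's identity the sum in \eqref{ir} is at most $C\eta^4+C\eta^2r^2$. Hence $V\in\cW_{C\eta}$.

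\subsection{Case (b): the permittivity}
Here $d=3$. The leading part of the medium is the diagonal matrix
\[
U=2\nabla\bb-(\dv\bb)I .
\]
It leaves an error of order $\eta^2$, which exceeds $g$ and must be removed. Besides multiplication operators, this error contains the first-order form
\[
\cQ(\Phi,u)=\sum_{j=1}^3\Big[(\partial_j\Phi_j,\bc_j\cdot u)+(\bc_j\cdot\Phi,\partial_ju_j)\Big],\qquad\bc_j=b_j'\,\bb .
\]
We cancel it by anisotropic laminates whose axes turn periodically. The same mechanism is responsible for the optical activity of cholesteric crystals \cite{dV}.

Choose $K\in(2\pi/L)\mathbb N$ with $\ell^7\le K\le2\ell^7$, and put $\tau=\eta K^{1/2}$. Then
\begin{equation}\label{small}
\tau\asymp g^{1/2}\ell^5,\qquad\tau^3+\eta^2K^{-1/2}=o(g)\quad\text{as }g\to0 .
\end{equation}
Fix a real Schwartz function $\chi$ of integral one whose Fourier transform is supported in $|k|\le1/10$. Let $\tilde\bc_j$ be the convolution of $\bc_j$ with $K^3\chi(K\cdot)$. Since $\|\bc_j\|_{C^1}\le C\eta^2$, we have
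\begin{equation}\label{moll}
\|\tilde\bc_j\|_{C^1}\le C\eta^2,\qquad|\tilde\bc_j-\bc_j|\le C\eta^2/K .
\end{equation}
Let $e_j$ be the coordinate vectors and $\xi_j=e_{j+1}$, with indices modulo $3$. Define
\begin{gather*}
\ba_j=-\frac{2K}{\tau}\,\tilde\bc_j,\qquad
A_j=\ba_j\xi_j^T+\xi_j\ba_j^T-(\ba_j\cdot\xi_j)\,\xi_j\xi_j^T,\\
Z=\sum_{j=1}^3\Big[A_j\cos(K\xi_j\cdot x)+\tau\,e_je_j^T\sin(K\xi_j\cdot x)\Big],\\
Y_1=\tfrac12\big(\bb\,(\Delta\bb)^T+(\Delta\bb)\,\bb^T\big),\qquad Y_2=\tfrac12\sum_j\ba_j\ba_j^T,\qquad Y=|\bb|^2I+Y_1-Y_2 .
\end{gather*}
The permittivity is
\begin{equation}\label{eps}
\e=I-U-Y+Z .
\end{equation}
It is smooth, real, symmetric and periodic. We have $\|\ba_j\|_{C^1}\le C\tau$, $|Z|\le C\tau$ and $|Y|\le C\tau^2$. The matrix $Z$ has no Fourier components in $|k|\le1$, and $U$ consists of first derivatives of $\bb$. Hence $\e-I\in\cW_{C\tau}$.

Call a quasiperiodic field \emph{slow} if its wave vectors satisfy $|p|\le2$. If $\Phi$ is slow, the wave vectors of $Z\Phi$ lie within $K/5$ of the six points $\pm K\xi_j$. On such fields $\curl\curl-1$ has the bounded inverse $\cG$ with symbol
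\[
\cG(p)=\frac{I-pp^T}{|p|^2-1}.
\]

\begin{lemma}\label{lam}
For slow fields $\Phi,u$ with the same quasimomentum,
\[
-(\cG Z\Phi,Zu)=(Y_2\Phi,u)+\cQ(\Phi,u)+O(\eta^2K^{-1})\|\Phi\|\,\|u\| .
\]
\end{lemma}
\begin{proof} This is proved in Appendix B. \end{proof}

\section{Justification of the gaps}

\subsection{Two separable operators}
Fix a quasimomentum and work on the cell $[0,L]^d$. Let $D=\nabla+\bb$, acting from scalar functions to vector fields, so that $D^*\Phi=\bb\cdot\Phi-\dv\Phi$. Its components $D_j=\partial_j+b_j$ act in different variables. For $V$ from \eqref{V} we have $H_V=D^*D$. On vector fields define
\[
\cH=-\Delta+|\bb|^2+2\nabla\bb-\dv\bb .
\]
This operator acts on the $j$-th component as $D_jD_j^*+\sum_{i\ne j}D_i^*D_i$. Let $\Pi$ be the orthogonal projection onto $\cS=\ker D^*$.

\begin{lemma}\label{sep}
(i) The spectra of $H_V$ and $\cH$ lie at distance at least $g/4$ from $1$.

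(ii) $\Pi$ commutes with $\cH$, and $(\cH w,w)=\|D^*w\|^2$ for $w\in H^2\cap\cS^\perp$.
\end{lemma}

\begin{proof}
(i) Each eigenvalue is a sum of $d$ points of \eqref{comb}. If it is less than $2$, it lies in one of the intervals $[jg,(j+\frac12)g]$. On the other hand $1=(n+\frac34)g$.

(ii) The formula for the components gives $\cH D=DH_V$. Let $\varphi_m$ be the eigenfunctions of $H_V$. The fields $D\varphi_m$ span $\cS^\perp$. The non-zero ones are eigenfunctions of both $\cH$ and $DD^*$, with equal eigenvalues. Both claims follow.
\end{proof}

\subsection{Case (a)}

\begin{theorem}\label{ta}
Let $d\ge3$. For every sufficiently small $\delta$ there is a smooth periodic $V\in\cW_\delta$ such that
\[
\dist(1,\sigma(H_V))\ge c\,\delta^2|\log\delta|^{-3}.
\]
\end{theorem}

\begin{proof}
The potential \eqref{V} belongs to $\cW_{C\eta}$, where $\eta=g^{1/2}\ell^{3/2}$. Choose $n$ in \eqref{par} so that $\delta/2\le C\eta\le\delta$, and apply Lemma \ref{sep}(i).
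\end{proof}

\begin{remark}
The same potential opens the gaps $((j+\frac12)g,(j+1)g)$ simultaneously throughout $[0,2]$.
\end{remark}

\subsection{Case (b)}

\begin{theorem}\label{tb}
For every sufficiently small $\delta$ there is a smooth periodic real symmetric permittivity with $\e-I\in\cW_\delta$ such that
\[
\dist(1,\sigma(\cM_\e))\ge c\,\delta^2|\log\delta|^{-10}.
\]
\end{theorem}

\begin{proof}
Take $\e$ from \eqref{eps}. Since $\e-I\in\cW_{C\tau}$, by \eqref{small} it suffices to show that for small $g$ no $\lambda$ with $|\lambda-1|\le g/8$ is in the spectrum. Suppose that one is. Applying $\e^{-1}\curl$ to a Bloch eigenfield, we obtain a quasiperiodic field $E$ with
\[
\curl\curl E=\lambda\e E,\qquad\|E\|=1 .
\]
We construct a test field which contradicts this equation.

\emph{Step 1.} Let $u$ be the orthogonal projection of $E$ onto the slow divergence-free fields. We have $\|(\curl\curl-1)E\|\le C\tau$. The operator $\curl\curl-1$ equals $-1$ on gradients, and is at least $3$ on divergence-free fields with $|p|>2$. Therefore
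\begin{equation}\label{u}
\|E-u\|+\|(\Delta+1)u\|\le C\tau .
\end{equation}
Let $w=u-\Pi u$. By Lemma \ref{sep}(ii), $\|(\cH-1)w\|\le\|(\cH-1)u\|\le C\tau$. Also $D^*w=D^*u=\bb\cdot u$. Hence
\[
\|w\|^2=\|D^*w\|^2-((\cH-1)w,w)\le C\eta^2+C\tau\|w\|,
\]
so $\|w\|\le C\tau$ and
\begin{equation}\label{one}
(\Pi u,E)=1+O(\tau).
\end{equation}

\emph{Step 2.} Put $\Phi=g(\cH-1)^{-1}\Pi u$. By Lemma \ref{sep},
\[
\|\Phi\|\le4,\qquad\dv\Phi=\bb\cdot\Phi,\qquad\|(\Delta+1)\Phi\|\le C\eta .
\]
If $\Phi_0$ is the slow part of $\Phi$, then $\|\Phi\|_{H^2}\le C$ and $\|\Phi-\Phi_0\|_{H^2}\le C\eta$. The test field is
\[
\Psi=\Psi_0+\Psi_1,\qquad\Psi_0=\Phi+\nabla(\bb\cdot\Phi),\qquad\Psi_1=\cG Z\Phi_0 .
\]
We have $\|\Psi_0-\Phi_0\|_{H^1}\le C\eta$ and $\|\Psi_1\|\le C\tau$. The identity $\dv\Phi=\bb\cdot\Phi$ gives, exactly,
\[
(\curl\curl-1)\Psi_0=-(\Delta+1)\Phi .
\]
Since $(\curl\curl-1)\Psi_1=Z\Phi_0$, we find
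\begin{equation}\label{res}
(\curl\curl-\e)\Psi=g\,\Pi u+F,
\end{equation}
where
\[
F=-|\bb|^2\Phi+U\nabla(\bb\cdot\Phi)+Y\Psi-Z(\Psi_0-\Phi_0)+U\Psi_1-Z\Psi_1 .
\]
Each term of $F$ has norm $O(\tau^2)$. By \eqref{u}, $(F,E)=(F,u)+O(\tau^3)$.

\emph{Step 3.} We evaluate $(F,u)$. First, $(Y\Psi,u)=(Y\Phi,u)+O(\tau^3)$. The fields $Zu$ and $\Psi_1$ have norms $O(\tau)$ and wave vectors $|p|\ge K/2$, while $\Psi_0-\Phi_0$ and $Uu$ have $H^1$ norms $O(\eta)$. Hence
\[
|(Z(\Psi_0-\Phi_0),u)|+|(U\Psi_1,u)|\le C\tau\eta/K=C\eta^2K^{-1/2}.
\]
Lemma \ref{lam} and the bound on $\Phi-\Phi_0$ give
\begin{equation}\label{t1}
-(Z\Psi_1,u)=(Y_2\Phi,u)+\cQ(\Phi,u)+O(\eta^2K^{-1}+\tau^3).
\end{equation}

For the remaining term introduce
\[
Tu=(\Delta+1)(\bb\cdot u)-\bb\cdot(\Delta+1)u=\sum_j\big(b_j''u_j+2b_j'\partial_ju_j\big).
\]
As $\dv u=0$, we have $\dv(Uu)=Tu$, and so
\[
(U\nabla(\bb\cdot\Phi),u)=-(\bb\cdot\Phi,Tu).
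\]
Both $(\Delta+1)u$ and $(\Delta+1)\Phi$ are $O(\tau)$. The first expression for $T$ and the symmetry of $\Delta$ thus show that $(\bb\cdot\Phi,Tu)=(T\Phi,\bb\cdot u)+O(\tau^3)$. Averaging the two sides and using the second expression for $T$, we get
\begin{equation}\label{t2}
(U\nabla(\bb\cdot\Phi),u)=-(Y_1\Phi,u)-\cQ(\Phi,u)+O(\tau^3).
\end{equation}
The forms $\cQ$ in \eqref{t1} and \eqref{t2} cancel. The multiplication operators add up to $-|\bb|^2I+Y+Y_2-Y_1=0$. By \eqref{small}, $(F,E)=o(g)$.

\emph{Step 4.} The equation for $E$ implies $((\curl\curl-\e)\Psi,E)=(\lambda-1)(\e\Psi,E)$. By \eqref{one}, \eqref{res} and Step 3, the left-hand side is $g+o(g)$. The modulus of the right-hand side is at most $\frac g8(4+C\tau)$. This is impossible for small $g$.
\end{proof}

\section{On the optimality and on two-phase media}
The upper bound is an application of the Birman--Schwinger principle, averaged over the quasimomentum. It rests on the following estimate.

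\begin{lemma}\label{int}
Let $d\ge3$ and $0<s\le1/4$. Put $w(p)=\big||p|^2-1\big|+s$ and $\Omega=\{p:\big||p|^2-1\big|\le1/2\}$. Then
\[
\mathcal I(k):=\int_{\Omega\cap(\Omega-k)}\frac{dp}{w(p)w(p+k)}\le C\min\Big(\frac1s,\frac{\log^2s}{|k|}\Big).
\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, $\mathcal I(k)\le\int_\Omega w^{-2}dp\le C/s$. For $k\ne0$ use the coordinates $t=|p|^2-1$, $t'=|p+k|^2-1$ and the angles around the axis $\R k$. If $\varrho\le2$ is the distance to this axis, integration over the angles turns $dp$ into $C|k|^{-1}\varrho^{d-3}dt\,dt'$. The second bound follows.
\end{proof}

\begin{theorem}\label{upper}
Let $\mathcal A=H_V$ with $V\in\cW_\delta$ and $d\ge3$, or let $\mathcal A=\cM_\e$ with $\e-I\in\cW_\delta$. If $\delta$ is sufficiently small, then
\[
\dist(1,\sigma(\mathcal A))\le C\delta^2|\log\delta|^3 .
\]
Neither $C$ nor the smallness condition depends on the lattice of periods.
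\end{theorem}

\begin{proof}
Write $\mathcal A=-\Delta+\mathcal B$ in the sense of forms. In case (a), $\mathcal B=W=V$. In case (b), on divergence-free fields, $\mathcal B=\curl W\curl$ with $W=\e^{-1}-I=I-\e+O(\delta^2)$. In both cases $W\in\cW_{C\delta}$, and the form of $\mathcal B$ is bounded on $H^1$ by $C\delta$.

Let $s=C_0\delta^2|\log\delta|^3$, where $C_0\ge1$ is fixed below. Regard $w$ as a Fourier multiplier, and let $P$ be the projection onto the wave vectors in $\Omega$. Outside $\Omega$ we have $w\ge(1+|p|^2)/5$. Young's inequality and $w\ge s$ give, for small $\delta$,
\begin{equation}\label{out}
|(\mathcal Bu,u)-(\mathcal BPu,Pu)|\le\tfrac14\|w^{1/2}(1-P)u\|^2+C\delta^2\|Pu\|^2\le\tfrac14\|w^{1/2}u\|^2 .
\end{equation}

For each quasimomentum let $n(\theta)$ be the number of eigenvalues of modulus greater than $1/4$ of the finite matrix $w^{-1/2}P\mathcal BPw^{-1/2}$. Its block between $p$ and $p+k$ has norm at most $C|\widehat W(k)|(w(p)w(p+k))^{-1/2}$. We bound $n(\theta)$ by $16$ times the squared Hilbert--Schmidt norm and integrate over the dual cell:
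\begin{equation}\label{hs}
\int n(\theta)\,d\theta\le C\sum_k|\widehat W(k)|^2\mathcal I(k)\le C\delta^2|\log\delta|^3 .
\end{equation}
The last step uses Lemma \ref{int} and \eqref{ir}. The range $|k|\le\delta^2$ contributes at most $C\delta^4/s\le C\delta^2$. Each of the $O(|\log\delta|)$ dyadic ranges between $\delta^2$ and $1$ contributes at most $C\delta^2\log^2\delta$, and so does the range $|k|>1$. The constant in \eqref{hs} does not depend on $C_0$.

By \eqref{out}, on a subspace of codimension $n(\theta)$ the form of $\mathcal A-1$ lies between those of the two multipliers
\[
t\pm\tfrac12(|t|+s),\qquad t=|p|^2-1 .
\]
The upper one is at most $2s$ when $t\le s$. The lower one is at least $-2s$ when $t\ge-s$. By the min-max principle, the number of eigenvalues of the cell problem in $[1-2s,1+2s]$ is at least $n_0(\theta)-2n(\theta)$. Here $n_0(\theta)$ counts the eigenvalues of the free problem in $[1-s,1+s]$, and $\int n_0\,d\theta\ge cs$. For large $C_0$, \eqref{hs} shows that $n_0>2n$ for some $\theta$.
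\end{proof}

Theorems \ref{ta}, \ref{tb} and \ref{upper} together give \eqref{main}. We now pass to media made of two materials.

\begin{theorem}\label{twophase}
Let $\delta$ be sufficiently small.
\begin{enumerate}
\item[(i)] Theorem \ref{ta} remains true, apart from smoothness, with $V$ taking only the values $\pm\delta$.
\item[(ii)] There is a periodic scalar $\e$, taking only the values $1$ and $1+\delta$, such that $\cM_\e$ has no spectrum in a subinterval of $[1/2,2]$ of length $c\,\delta^4|\log\delta|^{-10}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Take $V\in\cW_{\delta/2}$ from Theorem \ref{ta}. Let $V_m$ have the same periods, take the values $\pm\delta$, and converge weakly-$*$ to $V$. Only finitely many Fourier coefficients enter \eqref{ir}, so $V_m\in\cW_\delta$ for large $m$. Suppose that $\lambda_m\in\sigma(H_{V_m})$ converge to $\lambda$. The corresponding normalized Bloch eigenfunctions are bounded in $H^1_{\rm loc}$. A subsequence converges in $L^2_{\rm loc}$ to a non-zero Bloch eigenfunction of $H_V$, so $\lambda\in\sigma(H_V)$. Thus every compact subinterval of the gap persists for large $m$.

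(ii) We use three standard facts on $H$-convergence, see \cite{All,Tar}.
\begin{itemize}
\item Sequential lamination of the two phases produces every matrix $S$ with
\begin{equation}\label{laminate}
f(S-I)^{-1}=\delta^{-1}I+(1-f)Q,\qquad0<f<1,\quad Q\ge0,\quad\tr Q=1 .
\end{equation}
\item A measurable field of such matrices is an $H$-limit of two-phase coefficients $\e_m$. By locality, a periodic field is the limit of $\e_m$ with the same periods.
\item Let $\e_m$ $H$-converge to $S$, let $E_m\rightharpoonup E$ in $L^2_{\rm loc}$, and let $\curl E_m$ and $\dv(\e_mE_m)$ be bounded in $L^2_{\rm loc}$. Then $\e_mE_m\rightharpoonup SE$.
\end{itemize}

Define $a$ by $(a-1)^{-1}=2/\delta+1/3$. Let $S$ be $a$ times the permittivity given by Theorem \ref{tb} for the contrast $c_1\delta^2$. Then
\[
(S-I)^{-1}=(2/\delta+1/3)I+\Xi,\qquad|\Xi|\le Cc_1 .
\]
For a small constant $c_1$, \eqref{laminate} holds at every point with
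\[
f=\frac{3/\delta+1}{6/\delta+2+\tr\Xi},\qquad Q=\frac I3+\frac f{1-f}\Big(\Xi-\frac{\tr\Xi}3I\Big).
\]
The operator $\cM_S$ has a gap of the required length around $1/a$. It persists for $\cM_{\e_m}$ by the argument in (i). Indeed, normalized Bloch eigenfields $u_m$ with bounded eigenvalues are bounded in $H^1_{\rm loc}$, being divergence-free. The third fact, applied to $E_m=\e_m^{-1}\curl u_m$, allows passage to the limit in the equation.
\end{proof}

Three questions remain. The powers of the logarithm in \eqref{main} do not match, and we have not optimized them or the period $L$. Condition \eqref{ir} is used in an essential way in Theorem \ref{upper}. We therefore do not exclude that strong long-wave modulations give still wider gaps, while the lower bounds hold whether or not \eqref{ir} is imposed. Finally, for isotropic non-magnetic dielectrics in the class $\cW_\delta$ we have not determined the exponent. The loss in Theorem \ref{twophase}(ii) occurs because a fine mixture of isotropic phases of contrast $\delta$ has anisotropy only of order $\delta^2$.

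\appendix

\section{Proof of Lemma \ref{set}}
\emph{Periodicity.} We adapt the monotonicity argument by which V.~Totik \cite{Tot} makes the harmonic measures of a system of intervals rational, keeping control of the denominator.

Let $\alpha=(\alpha_j)$ range over the compact box $0\le|I_j|\le\vartheta g$, and let $m_j(\alpha)=\nu(I_j)$. By (F3), $m_j$ is the $\nu_0$-integral of the harmonic measure of $I_j$ in $\mathbb C\setminus\Sigma$. It is therefore continuous in $\alpha$, vanishes when $I_j$ is a point, and does not decrease when another band shrinks. Also $\nu\ge\nu_0$ on $\Sigma$, and the density of $\nu_0$ is at least $c$ on $[0,3]$.

We mark by a star the objects for which all $|I_j|=\vartheta g$. Then $m_j^*\ge cg$, and the numbers $\tilde m_j=\lfloor Lm_j^*\rfloor/L$ are positive. Minimize $\sum\alpha_j$ under the constraints $m_j(\alpha)\ge\tilde m_j$. At a minimizer every constraint is an equality, since otherwise the corresponding band could be shortened. So $L\nu([0,\alpha_j])\in\mathbb Z$ for all $j$, and by (F1) all $v\in\cT$ have period $L$.

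\emph{Lengths of the bands.} The measure $\nu$ is the balayage of $\nu^*$ onto $\Sigma$. The mass which it moves to $[\beta_N,\infty)$ is
\begin{equation}\label{mass}
\int_{\Sigma^*\setminus\Sigma}\omega_N\,d\nu^*=\sum_j(m_j^*-\tilde m_j)\le N/L\le Cg^3 .
\end{equation}
Suppose that $|I_j|<\vartheta g/2$ for some $j$. The last quarter of $I_j^*$ then lies at distance at least $\vartheta g/4$ from $\Sigma$. Comparison with the Poisson integral in the two half-planes gives $\omega_N(z)\ge c|\operatorname{Im}z|$ for $|z|\le4$. By the mean value property, $\omega_N\ge cg$ on that quarter. The integral in \eqref{mass} is then at least $cg^2$, which is impossible for small $g$.

\emph{The estimate \eqref{hm}.} Rescale so that $g=1$, and write $z=x+iy$. Put
\[
\zeta=\frac{\sin\pi(z-\vartheta/4)}{\sin(\pi\vartheta/4)},\qquad\phi(z)=\log\big|\zeta+\sqrt{\zeta^2-1}\big|,
\]
with the branch for which $\phi\ge0$. The function $\phi$ is continuous, and it is harmonic outside $\bigcup_{m\in\mathbb Z}[m,m+\vartheta/2]$. The difference $\phi-\pi|y|$ is bounded, harmonic in each half-plane and non-negative on the real axis. Hence $\pi|y|\le\phi\le\pi|y|+C$.

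Let $t\in J_i$ and $r=\min(i,|i-j|)-1$. We may assume $r\ge1$. The square $|x-t|<r$, $|y|<r$ lies in $x>0$, where $\Sigma$ contains the intervals $[m,m+\vartheta/2]$. On the part of $\Sigma$ inside the square, $\omega_j=\omega_j(\alpha_i)$. The function
\[
\frac{(x-t)^2-y^2}{r^2}+\frac{2\phi(z)}{\pi r}
\]
is harmonic in the square outside $\Sigma$. In the closed square it is at least $(x-t)^2/r^2+|y|/r$, so it is non-negative on $\Sigma$ and at least $1$ on the sides. By the maximum principle it majorizes $|\omega_j-\omega_j(\alpha_i)|$. Its value at $z=t$ is at most $C/r$, which proves \eqref{hm}. \qed

\section{Proof of Lemma \ref{lam}}
The $j$-th term of $Z$ is $\sum_\pm Z_\pm e^{\pm iK\xi\cdot x}$, where
\[
\xi=\xi_j,\qquad Z_\pm=\tfrac12\big(A_j\mp i\tau e_je_j^T\big).
\]
The wave vectors of $Z_\pm\Phi$ and $Z_\pm u$ satisfy $|p|\le K/5$. Terms with different $j$ or different signs are therefore orthogonal. For $|p|\le K/5$ and $p_\perp=p-(p\cdot\xi)\xi$, Taylor's formula gives
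\begin{equation}\label{taylor}
-\cG(p\pm K\xi)=\xi\xi^T\pm\frac1K\big(\xi p_\perp^T+p_\perp\xi^T\big)+O\Big(\frac{1+|p|^2}{K^2}\Big).
\end{equation}
The remainder contributes at most
\[
CK^{-2}\|Z_\pm\Phi\|_{H^1}\|Z_\pm u\|_{H^1}\le C\tau^2K^{-2}\|\Phi\|\,\|u\|=C\eta^2K^{-1}\|\Phi\|\,\|u\| .
\]

Since $A_j\xi=\ba_j$ and $e_j\cdot\xi=0$, we have $\xi\cdot Z_\pm u=\frac12\ba_j\cdot u$ for both signs. The first term of \eqref{taylor} thus contributes $\frac12(\ba_j\cdot\Phi,\ba_j\cdot u)$, and the sum over $j$ is $(Y_2\Phi,u)$.

In the second term $p_\perp$ acts as $-i\nabla_\perp$, and
\[
-i\nabla_\perp\cdot\big((Z_+-Z_-)u\big)=-\tau\,\partial_ju_j .
\]
This term therefore contributes
\[
-\frac{\tau}{2K}\Big[(\partial_j\Phi_j,\ba_j\cdot u)+(\ba_j\cdot\Phi,\partial_ju_j)\Big]
=(\partial_j\Phi_j,\tilde\bc_j\cdot u)+(\tilde\bc_j\cdot\Phi,\partial_ju_j).
\]
By \eqref{moll}, the sum over $j$ differs from $\cQ(\Phi,u)$ by at most $C\eta^2K^{-1}\|\Phi\|\,\|u\|$. \qed

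\begin{thebibliography}{25}

\bibitem{All}
G. Allaire, ``Shape Optimization by the Homogenization Method'', Springer, New York, 2002.

\bibitem{AGQ}
H. Ammari, Y. Gao and J. Qiu, \emph{The Maxwell Bethe--Sommerfeld problem I: Thin-layer induction and results for planar TE modes}, arXiv:2611.20188 (2026).

\bibitem{BD}
J. Breuer and M. Duits, \emph{The Nevai condition and a local law of large numbers for orthogonal polynomial ensembles}, Adv. Math., \textbf{265} (2014), 441--484.

\bibitem{DFG}
D. Damanik, J. Fillman and A. Gorodetski, \emph{Multidimensional almost-periodic Schr\"odinger operators with Cantor spectrum}, Ann. Henri Poincar\'e, \textbf{20} (2019), 1393--1402.

\bibitem{FK}
A. Figotin and P. Kuchment, \emph{Band-gap structure of spectra of periodic dielectric and acoustic media. I, II}, SIAM J. Appl. Math., \textbf{56} (1996), 68--88 and 1561--1620.

\bibitem{Fil}
N. Filonov, \emph{Gaps in the spectrum of the Maxwell operator with periodic coefficients}, Comm. Math. Phys., \textbf{240} (2003), 161--170.

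\bibitem{GH}
F. Gesztesy and H. Holden, ``Soliton Equations and Their Algebro-Geometric Solutions, Vol. I'', Cambridge University Press, Cambridge, 2003.

\bibitem{HL}
R. Hempel and K. Lienau, \emph{Spectral properties of periodic media in the large coupling limit}, Comm. Partial Differential Equations, \textbf{25} (2000), 1445--1470.

\bibitem{HCS}
K.M. Ho, C.T. Chan and C.M. Soukoulis, \emph{Existence of a photonic gap in periodic dielectric structures}, Phys. Rev. Lett., \textbf{65} (1990), 3152--3155.

\bibitem{JM}
R. Johnson and J. Moser, \emph{The rotation number for almost periodic potentials}, Comm. Math. Phys., \textbf{84} (1982), 403--438.

\bibitem{Ku}
P. Kuchment, \emph{The mathematics of photonic crystals}, in ``Mathematical Modeling in Optical Science'', SIAM, Philadelphia (2001), 207--272.

\bibitem{Mai}
L. Maiwald et al., \emph{Control over light emission in low-refractive-index artificial materials inspired by reciprocal design}, Adv. Optical Mater., \textbf{10} (2022), 2100785.

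\bibitem{Men}
H. Men, K.Y.K. Lee, R.M. Freund, J. Peraire and S.G. Johnson, \emph{Robust topology optimization of three-dimensional photonic-crystal band-gap structures}, Opt. Express, \textbf{22} (2014), 22632--22648.

\bibitem{SZ}
R. Salem and A. Zygmund, \emph{Some properties of trigonometric series whose terms have random signs}, Acta Math., \textbf{91} (1954), 245--301.

\bibitem{SY}
M. Sodin and P. Yuditskii, \emph{Almost periodic Sturm--Liouville operators with Cantor homogeneous spectrum}, Comment. Math. Helv., \textbf{70} (1995), 639--658.

\bibitem{Tar}
L. Tartar, ``The General Theory of Homogenization'', Springer, Berlin, 2009.

\bibitem{Tot}
V. Totik, \emph{Polynomial inverse images and polynomial inequalities}, Acta Math., \textbf{187} (2001), 139--160.

\bibitem{dV}
H. de Vries, \emph{Rotatory power and other optical properties of certain liquid crystals}, Acta Cryst., \textbf{4} (1951), 219--226.

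\bibitem{Wit}
E. Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom., \textbf{17} (1982), 661--692.

\bibitem{Zh}
V.V. Zhikov, \emph{Gaps in the spectrum of some elliptic operators in divergent form with periodic coefficients}, St. Petersburg Math. J., \textbf{16} (2005), 773--790.

\end{thebibliography}

\end{document}
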